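# Uniqueness and weak contraction for convex gradient flows in normed spaces and for Finsler heat flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gradient curves of convex functions on a real Banach space are unique if and only if the space is a Hilbert space or a strictly convex plane. For smooth, strongly convex, possibly asymmetric norms on $\mathbb R^n$, uniqueness holds exactly when $n\le2$ or the norm is Randers. Contraction up to a constant holds exactly when $n\le 2$ or the norm is Euclidean. The heat flow of a compact Finsler manifold is Lipschitz for the Wasserstein distance at some positive time only if the manifold is Riemannian.

## 1. Introduction

Let $(X,F)$ be a real Banach space, or a finite-dimensional space with a possibly asymmetric norm. The dual norm is $H(p)=\sup\{p(v):F(v)\le1\}$. Let $f:X\to(-\infty,\infty]$ be proper, convex and lower semicontinuous. A *gradient curve* of $f$ is a curve $x\in W^{1,2}_{\rm loc}([0,\infty);X)$ such that $f\circ x$ is finite and locally absolutely continuous on $[0,\infty)$ and, for a.e. $t$,

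$$p(x')=F(x')^2=H(p)^2\qquad\text{for some }p\in-\partial f(x).$$

For a.e. $t$ we have $(f\circ x)'=-q(x')$ for every $q\in-\partial f(x)$. Hence $p$ minimizes $H$ on $-\partial f(x)$, and $x$ is a curve of maximal slope in the sense of [AGS, OZ]. In reflexive spaces the two notions agree for initial points of finite energy.

We say that $(X,F)$ has *uniqueness* if, for every such $f$, a gradient curve is determined by its initial point. It has *weak contraction* if there is a constant $C$ such that

$$F(y(t)-x(t))\le C\,F(y(0)-x(0))\tag{1}$$

for every $f$, all gradient curves $x,y$ of $f$, and all $t\ge0$.

### Previous results

In Hilbert spaces (1) holds with $C=1$ [Br]. Uniqueness fails trivially if the norm is not strictly convex. The strictly convex case was raised by Ambrosio, Gigli and Savaré [AGS, Introduction].

Ohta and Sturm [OS2] showed that (1) can fail with $C=1$, and Ohta [O] proved that $C=1$ characterizes inner products. He notes that no quantitative estimate is known and that even uniqueness is unclear, and he proposes (1) in [O, Remark 3.3]. Non-uniqueness is known for other doubly nonlinear equations (see [OSS, §3]). I know of no earlier example with a convex, time-independent energy and a strictly convex norm.

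The Finsler heat flow is a Wasserstein gradient flow [OS1], and uniqueness for the entropy flow can be proved without contraction [G]. Ohta and Sturm [OS2] showed that on a non-Euclidean Minkowski space it has no Lipschitz bound of the form $e^{Kt}$. Ohta and Zhao [OZ, §4.5] ask whether *any* weaker contraction estimate holds for convex functions, and point to heat flow as the main application.

### New results

**Theorem A.** *A real Banach space has uniqueness if and only if it is a Hilbert space or is two-dimensional and strictly convex.*

No regularity of the norm is assumed. In this generality our counterexample may take the value $+\infty$. In $L^q$ spaces it is Lipschitz (Remark 7).

A *Minkowski norm* is a possibly asymmetric norm on $\mathbb R^n$ that is smooth away from $0$, with $D^2(F^2)>0$. A norm is *Randers* if it is a Euclidean norm plus a linear form. Equivalently, its unit ball is an ellipsoid, not necessarily centered at $0$.

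**Theorem B.** *Let $F$ be a Minkowski norm on $\mathbb R^n$.*

1. *Uniqueness holds if and only if $n\le2$ or $F$ is Randers.*
2. *Weak contraction holds if and only if $n\le2$ or $F$ is Euclidean.*

*Whenever one of these properties fails, it fails for convex functions in $C^1(\mathbb R^n)$.*

If $x$ is a gradient curve of $f$, then $\lambda x(\mu t)$ is one of $\mu\lambda^2f(\cdot/\lambda)$ for $\lambda,\mu>0$. So when (1) fails, curves starting arbitrarily close together can be arbitrarily far apart at any prescribed time. No modulus of continuity independent of $f$ survives.

**Theorem C.** *Let $(M,F)$ be a closed connected Finsler manifold with a smooth positive probability measure $\mathfrak m$ and heat semigroup $P_t$. Fix $t>0$. Then $P_t$ is Lipschitz for $W_2$ on smooth probability densities if and only if $F$ is Riemannian. Otherwise, for every $1\le q<\infty$, there are smooth probability densities $\rho_N\to1$ uniformly with*

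$$\frac{W_1((P_t\rho_N)\mathfrak m,\mathfrak m)}{W_q(\rho_N\mathfrak m,\mathfrak m)}\longrightarrow\infty .$$

The counterexamples in Theorems A and B come from prescribing the path of $-df$ and letting two curves follow it with different timing. A loop of size $\varepsilon$ in this path costs a loss of slope of order $\varepsilon^2$. Unless the unit sphere is a quadric, it can increase the separation of the curves by a factor $1+c\varepsilon$. We then use loops with $\sum\varepsilon_j^2<\infty=\sum\varepsilon_j$.

## 2. Chains of covectors

In §§2–4, $Y\subset X$ is a three-dimensional subspace with strictly convex unit ball, and $H$ is the dual norm of $F|_Y$. Then $H$ is $C^1$ away from $0$, and $u(p)=DH(p)$ is the unique unit vector with $p(u(p))=H(p)$.

Given a ray in $Y^*$, choose linear coordinates in which it is spanned by $(0,0,1)$. For $z$ in a small open disc $U\subset\mathbb R^2$ about $0$, which we call a *chart*, put

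$$h(z)=H(z,1),\qquad \xi_z=\frac{(z,1)}{h(z)},\qquad u_z=u(\xi_z)=\big(\nabla h(z),\,h(z)-z\cdot\nabla h(z)\big).$$

For $z,z'\in U$ we always write

$$w=z'-z,\qquad a=\nabla h(z')-\nabla h(z),\qquad \beta(z,z')=h(z)-h(z')+\nabla h(z')\cdot w\ge0 .$$

Then

$$\xi_z(u_{z'})=1-\beta(z,z')/h(z),\qquad \beta(z,z')+\beta(z',z)=a\cdot w.$$

Since $\nabla h$ is continuous, we may shrink $U$ so that

$$D(z,z'):=-\log\xi_z(u_{z'})\le|z-z'|.$$

### Moves and chains

A *move* from $z$ to $z'\ne z$ has parameters $b>0$ and $\theta\in(\beta(z,z')/h(z),1)$. Write $r=1-\theta$, so that $0<r<\xi_z(u_{z'})$. The move is the polygonal path

$$\rho\xi_z\ \to\ \rho e^{-b}\xi_z\ \to\ \rho e^{-b}r\xi_{z'}\ \to\ \rho e^{-2b}r\xi_{z'}$$

in $Y^*$, where $\rho>0$ is its *size*. Its middle edge is its *turn*, and the other two edges are its *buffers*. Its *cost* is $\kappa=2b-\log r$. It is *standard* if $b=|w|$.

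A *chain* is a concatenation of moves, either finite or infinite in the backward direction. We scale it to end where $H=1$. Its cost is the sum of the costs of its moves, and it is standard if all its moves are. It is *admissible* if $p(u(q))>H(q)$ whenever $p$ strictly precedes $q$ on the path. If $z_p,z_q$ are the chart coordinates of the rays through $p,q$, this reads

$$\log H(p)-\log H(q)>D(z_p,z_q).\tag{2}$$

**Lemma 1.** *$H$ strictly decreases along every chain. It suffices to check (2) for $p,q$ on different turns. For such a pair, the left side of (2) exceeds $\sum b$, summed from the move of $p$ to the move of $q$ inclusive. In particular, standard chains are admissible.*

*Proof.* On a turn, $H$ is convex, and its derivative at the final endpoint is a positive multiple of $r-\xi_z(u_{z'})<0$. So the derivative is negative on the whole turn. This gives the monotonicity, and it gives (2) for two points of one turn.

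Sliding $p$ forward or $q$ backward along a buffer decreases the left side of (2) and leaves the right side unchanged. This reduces (2) to points on different turns. For such points, each move in the sum has a whole buffer between $p$ and $q$. Finally, $\sum|w|\ge|z_p-z_q|\ge D(z_p,z_q)$. ∎

Given a move and $\delta\in\ker\xi_z$, define

$$\tau=\frac{\xi_{z'}(\delta)}{1-r\xi_{z'}(u_z)},\qquad \hat\delta=\delta+r\tau u_z,\qquad \delta'=\hat\delta-\tau u_{z'}.\tag{3}$$

Then $|\tau|\le C|\delta|/\theta$ and

$$\xi_z(\delta)=0,\qquad(\xi_z-r\xi_{z'})(\hat\delta)=0,\qquad\xi_{z'}(\delta')=0.\tag{4}$$

The map $\delta\mapsto\delta'$ projects $\ker\xi_z$ onto $\ker\xi_{z'}$ along $u_{z'}-ru_z$. It is invertible because $\xi_z(u_{z'})>r$.

Identify $d\in\mathbb R^2$ with $\delta=(d,-z\cdot d)\in\ker\xi_z$, and write $a\otimes w$ for the map $d\mapsto(w\cdot d)a$. Then $\delta\mapsto\delta'$ has the matrix

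$$T=I-\frac{(a+\theta\nabla h(z))\otimes w}{\theta h(z')+(1-\theta)\beta(z',z)}.\tag{5}$$

In particular, $T$ fixes the vectors orthogonal to $w$. The matrix of a finite chain is the ordered product of the matrices of its moves.

**Lemma 2 (realization).** *Consider an admissible chain with sizes $\rho_k$, parameters $\theta_k$ and matrices $T_k$. Let $d_k$ be nonzero vectors with $d_{k+1}=T_kd_k$.*

*(a) If the chain is infinite and*

$$\sum_k\rho_k|d_k|/\theta_k<\infty,\tag{6}$$

*then some proper lower semicontinuous convex function on $X$ has two different gradient curves starting at $0$.*

*(b) If the chain is finite, some convex function on $X$ has gradient curves with $|y(0)-x(0)|\le C|d_{\rm first}|$ and $|y(t)-x(t)|\ge c|d_{\rm last}|$ for some $t$. The constants $c,C>0$ depend only on the chart.*

*(c) Suppose that $X$ is finite-dimensional and $F$ is strictly convex and differentiable away from $0$. If the chain is finite or converges in the backward direction, the function in (a) or (b) can be taken in $C^1(X)$.*

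*Proof.* We parametrize the chain in two ways, $p(t)$ and $\tilde p(t)$. Both traverse each edge affinely and take the same time to do so. These times are chosen so short that the integrals of $H^2$ over the edges have a finite sum.

At each endpoint $q$ of a turn, $\tilde p$ pauses for time $\sigma^+/H(q)$ and $p$ pauses for time $\sigma^-/H(q)$. Here $\sigma=r\tau$ at the first endpoint and $\sigma=-\tau$ at the second, with $\tau$ computed from $d_k$ by (3). By (6), the pauses also contribute a finite amount to $\int H^2$. Since $H\ge1$, the total time is finite. We start both clocks at $0$, and let both paths rest forever at the final point.

Put

$$x(t)=\int_0^tH(p)u(p),\qquad y(t)=y_0+\int_0^tH(\tilde p)u(\tilde p),$$

where $y_0=0$ in (a) and $y_0=\delta_{\rm first}$ in (b). In (a), (6) gives $\delta_k\to0$ as $k\to-\infty$. Therefore, at corresponding points of the three edges of move $k$, the position of $y$ minus that of $x$ equals $\delta_k$, $\hat\delta_k$ and $\delta_{k+1}$ respectively.

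Extend each covector of the chain to $X$ with the same dual norm, by the Hahn–Banach theorem. Define affine functions

$$A_s(v)=-\int_0^sH(p)^2-p(s)(v-x(s)).$$

Then

$$A_t(x(t))-A_s(x(t))=\int_s^t\big(p(s)-p(\zeta)\big)(x'(\zeta))\,d\zeta\ \ge0,\tag{7}$$

with strict inequality unless $p(s)=p(t)$. For $s<t$ this follows from admissibility, and for $s>t$ from the decrease of $H$. Also $A_s(x(0))\to0$ as $s\to0$, because

$$|p(s)(x(s)-x(0))|\le CH(p(s))\int_0^sH(p)\le C\int_0^sH(p)^2.$$

Hence $f=\sup_sA_s$ satisfies $f(x(t))=-\int_0^tH(p)^2$ for $t\ge0$ and $-p(t)\in\partial f(x(t))$ for $t>0$. So $x$ is a gradient curve of $f$.

The same construction for $y$ gives affine functions $\tilde A_s$. We claim that the two families coincide. Their linear parts agree at corresponding points. For the constant terms,

$$\tfrac d{ds}A_s(0)=p'(s)(x(s)).$$

This vanishes during pauses. On edges it equals its counterpart for $y$, by (4). Both constant terms tend to $0$ as $s\to0$; in (b) this uses $p(0)(y_0)=0$. This proves the claim, so $y$ is also a gradient curve of $f$.

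For large $t$ we have $y(t)-x(t)\in\delta_{\rm last}+\mathbb Ru_{\rm last}$. This proves (a) and (b).

In (c) the norm-preserving extensions are unique and depend continuously on the covector. Adjoin the limit $A_0$ to the family, which becomes compact. Inequality (7) stays strict for $s=0<t$, since $(p(0)-q)(u(q))$ is nonnegative and strictly increases along each buffer. Thus exactly one affine function is active at each point of either curve, and $f$ is differentiable there.

We use the extension theorem of Azagra and Mudarra [AM]. Let $(f,G)$ be a Whitney $C^1$ jet on a compact subset of $\mathbb R^n$. It extends to a convex $C^1$ function if $f(v)\ge f(v')+G(v')(v-v')$ always holds, with equality only when $G(v)=G(v')$. These hypotheses hold for $(f,df)$ on any compact set of differentiability points of a finite convex function.

Apply the theorem to $x([0,t_1])\cup y([0,t_1])$ with $t_1$ large. Continue both curves past $t_1$ by Peano's theorem. The energy identity and an affine lower bound for the function exclude blow-up. ∎

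### Two standard moves

A *soft move* has $\theta=b=|w|$. By (5),

$$T=I+O(|a|+|w|).\tag{8}$$

If $a\ne0$, then $a\cdot w>0$, since $h$ is convex and $C^1$. In this case the *hard move* has $b=|w|$ and

$$\theta=\frac{\beta(z,z')+|w|\,a\cdot w}{h(z)}.$$

The denominator in (5) is then $(1+O(|w|))\,a\cdot w$, and $\theta=O(a\cdot w)$. Hence

$$T=I-(1+O(|w|))\frac{a\otimes w}{a\cdot w}+O(|w|).\tag{9}$$

We shrink $U$ so that both moves are allowed and cost at most $4|w|$, the matrix in (8) is within $1/2$ of $I$, and the scalar factor in (9) lies in $[1/2,2]$.

## 3. Amplification

Call a chart *regular* if $h\in C^2(U)$ and $Q=D^2h$ is Lipschitz and uniformly positive definite. Put $\langle d,d'\rangle_z=d\cdot Q(z)^{-1}d'$, with norm $|\cdot|_z$.

**Lemma 3 (rotation).** *Let $z$ lie in a compact subset of a regular chart, and let $|d|_z=|d'|_z>0$. For small $\varepsilon$ there is a standard chain from $z$ to $z$, of cost $O(\varepsilon^2)$, whose matrix is within $O(\varepsilon^2)$ of*

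$$v\longmapsto \langle v,d\rangle_z\,d'/|d|_z^2 .$$

*It stays within $\varepsilon^4$ of $z$ and has $O(\varepsilon^{-2})$ moves, each with $\theta\ge c\varepsilon^8$. The partial products of its matrices are bounded. All constants are uniform.*

*Proof.* For a unit vector $e$, make a hard move from $z$ to $z+\varepsilon^4e$ and a soft move back. By (8) and (9), the resulting matrix is

$$I-\frac{Q(z)e\otimes e}{e\cdot Q(z)e}+O(\varepsilon^4).\tag{10}$$

The main term is the $\langle\cdot,\cdot\rangle_z$-orthogonal projection onto the line $\{v:e\cdot v=0\}$.

Divide the $\langle\cdot,\cdot\rangle_z$-angle $\phi\le\pi$ from $d$ to $d'$ into $m=\lceil\varepsilon^{-2}\rceil$ equal parts, and project successively onto the $m+1$ resulting lines. The product of these projections is the required map multiplied by $\cos^m(\phi/m)=1+O(1/m)$. Each move has $|\cdot|_z$-operator norm at most $1+O(\varepsilon^4)$. The accumulated error and the cost are both $O(m\varepsilon^4)$. The bound on $\theta$ follows from $\beta\ge c|w|^2$. ∎

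At a point $z$ where $Q$ is differentiable, define

$$R_z(w)=\frac{D^3h(z)(w,w,w)}{Q(z)(w,w)},\qquad R_z(0)=0 .$$

**Proposition 4.** *Suppose that $R_{z_0}$ is not linear at some such point $z_0$ of a regular chart. Then there is an admissible infinite chain, convergent in the backward direction, with nonzero vectors $d_k$ satisfying (6).*

*Proof.* We have $R_{z_0}(sw)=sR_{z_0}(w)$ for all real $s$. So there are nonzero vectors with

$$w_1+w_2+w_3=0,\qquad \gamma:=\tfrac12\sum_iR_{z_0}(w_i)>0.$$

*One loop.* Put $z_i=z_{i-1}+\varepsilon w_i$, so that $z_3=z_0$, and put $w_4=w_1$. Let $w^\perp$ denote $w$ rotated by a right angle. Define positive numbers $c_i$ by

$$c_1=1,\qquad |c_{i+1}w_{i+1}^\perp|_{z_i}=|c_iw_i^\perp|_{z_i}.$$

Begin with the chain of Lemma 3 at $z_0$, with $d=d'=w_1^\perp$. Then, for $i=1,2,3$, do the following.

- Make a *long move* from $z_{i-1}$ to $z_i$, with $\theta=b=K\varepsilon^2$.
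- Apply Lemma 3 at $z_i$, with $d=c_iw_i^\perp$ and $d'=c_{i+1}w_{i+1}^\perp$.

The loop stays within $O(\varepsilon)$ of $z_0$, independently of $K$, and $D(z,z')\le C|z-z'|^2$. Fix $K$ so large that $D<K\varepsilon^2$ for any two points visited by loops of parameter at most $2\varepsilon$. In particular, the long moves are allowed.

By (5), the matrix of the $i$th long move is bounded and fixes $w_i^\perp$. So the loop has cost $O(\varepsilon^2)$, bounded partial products, and matrix

$$\Gamma_\varepsilon\Pi+O(\varepsilon^2).$$

Here $\Pi$ is the $\langle\cdot,\cdot\rangle_{z_0}$-orthogonal projection onto $\mathbb Rw_1^\perp$, and $\Gamma_\varepsilon=c_4$. Since $|w^\perp|_z^2=Q(z)(w,w)/\det Q(z)$,

$$\Gamma_\varepsilon^2=\prod_{i=1}^3\frac{Q(z_i)(w_i,w_i)}{Q(z_{i-1})(w_i,w_i)},\qquad\text{and so}\qquad\log\Gamma_\varepsilon=\gamma\varepsilon+o(\varepsilon).\tag{11}$$

*The chain.* Let $\varepsilon_j=j^{-2/3}$. Concatenate the corresponding loops in the order $\dots,j_0+2,j_0+1,j_0$, with $j_0$ large. The total cost is finite and the chart coordinates tend to $z_0$. So the chain is bounded and converges in the backward direction.

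To check admissibility, take $p,q$ on different turns. If the sum in Lemma 1 contains only standard moves, (2) holds as in that lemma. Otherwise, let the last long move in the sum belong to loop $j$. Then $p$ and $q$ belong to loops of parameter at most $\varepsilon_{j-1}\le2\varepsilon_j$. Hence $\sum b\ge K\varepsilon_j^2>D(z_p,z_q)$.

*The vectors.* Write the matrix of loop $j$ as $\Gamma_{\varepsilon_j}(\Pi+E_j)$. For large $j_0$ we have $\sum_{j\ge j_0}\|E_j\|\le1/4$ in the $|\cdot|_{z_0}$-operator norm. If $v$ is a unit vector in the range of $\Pi$, all the vectors

$$(\Pi+E_{j+1})\cdots(\Pi+E_J)v$$

lie within $e^{1/4}-1<1/2$ of $v$. Letting $J\to\infty$ along a diagonal subsequence gives bounded nonzero vectors $v_j$ with $v_{j-1}=(\Pi+E_j)v_j$.

Let the vector entering loop $j$ be $v_j/\prod_{i=j_0}^j\Gamma_{\varepsilon_i}$. This defines an orbit $(d_k)$. By (11), $|d_k|\le C\exp(-cj^{1/3})$ throughout loop $j$. That loop therefore contributes at most $C\varepsilon_j^{-10}\exp(-cj^{1/3})$ to (6), which is summable in $j$. ∎

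## 4. Rigidity

**Lemma 5.** *Suppose that every ray of $Y^*$ has a regular chart in which $R_z$ is linear for a.e. $z$. Then $F|_Y$ is Randers.*

*Proof.* Write $R_z=3\ell$. Then $h_{ijk}=h_{ij}\ell_k+h_{jk}\ell_i+h_{ik}\ell_j$ almost everywhere. Contracting with $Q^{-1}$ gives $\nabla\log\det Q=4\ell$. Hence the Lipschitz matrix $G=(\det Q)^{-3/4}Q$ satisfies $\partial_wG(w,w)=0$ for all $w$. That is,

$$\partial_1G_{11}=\partial_2G_{22}=0,\qquad \partial_2G_{11}+2\partial_1G_{12}=0,\qquad\partial_1G_{22}+2\partial_2G_{12}=0.$$

Thus the distribution $\partial_2^2G_{11}=\partial_1^2G_{22}$ is constant, and $G$ is a polynomial. So $Q=(\det G)^{-3/2}G$ is real analytic.

The Maschke–Pick–Berwald theorem [NS, Chapter II] says that a smooth nondegenerate surface in affine $3$-space lies in a quadric if its cubic form is divisible by its second fundamental form. For the graph of $h$, these forms are $D^3h$ and $D^2h$. So the graph lies in a quadric.

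The projective map $(z,s)\mapsto(z,1)/s$ takes the graph onto an open part of $\{H=1\}$. This surface is connected and analytic, so all of it lies in a quadric. The quadric must be an ellipsoid. Its support function $F|_Y$ is then a Euclidean norm plus a linear form. ∎

The next step shows that uniqueness itself forces the regularity used so far. The proof uses an extremal norm, as in the theory of the joint spectral radius [RS], and the link between monotonicity and quasiconformality in [K].

**Proposition 6.** *If $X$ has uniqueness, then every ray of $Y^*$ has a regular chart.*

*Proof.* Call a ray *spanning* if the image under $u$ of each neighborhood of it spans $Y$. The spanning rays form a closed set. This set is nonempty, since otherwise compactness would give finitely many planes covering the unit sphere of $Y$.

All rays of a regular chart are spanning, because the derivatives of $u_z$ span $\ker\xi_z$. By connectedness it therefore suffices to show that a spanning ray has a regular chart. Take a chart $U$ centered at such a ray.

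*Step 1. There is $C$ such that $\|T\|\le Ce^\kappa$ for every finite standard chain with matrix $T$ and cost $\kappa$.*

First consider a standard chain from $0$ to $0$. If $T$ has spectral radius $\Lambda>e^\kappa$, there is a real vector $d\ne0$ with $|T^{-j}d|\le C\Lambda^{-j}$. Repeating the chain backward forever gives an admissible chain satisfying (6). By Lemma 2, this contradicts uniqueness.

So the matrices $e^{-\kappa}T$ of these closed chains, together with $I$, form a semigroup $\mathcal S$ with bounded traces and determinants. Suppose that $\|S_j\|\to\infty$ for some $S_j\in\mathcal S$. A limit of $S_j/\|S_j\|$ is then a rank-one matrix $d\otimes\eta$ with $\eta\cdot Sd=0$ for all $S\in\mathcal S$. Since $I\in\mathcal S$, the line $\mathbb Rd$ is invariant under $\mathcal S$.

Let $\delta=(d,0)$ and take $z\in U$ with $z\cdot d\ne0$. Make a standard move from $0$ to $z$ with variable $r$, followed by a fixed standard move back. The latter is invertible. So the vectors $\delta+r\tau u_0-\tau u_z$ of (3) are parallel for all allowed $r$. As $\tau\ne0$, this is impossible if $\delta,u_0,u_z$ are linearly independent.

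Hence $u_z\in\operatorname{span}(\delta,u_0)$, and by continuity this holds on all of $U$. This contradicts the spanning property, so $\mathcal S$ is bounded. Any standard chain can be closed up at $0$ by at most two soft moves. These have bounded costs and bounded inverse matrices, which proves Step 1.

*Step 2. An invariant family of norms.*

Let $N_z(d)$ be the supremum of $e^{-\kappa}|Td|$ over all finite standard chains starting at $z$, including the empty chain. This is a norm with $|d|\le N_z(d)\le C|d|$. For each standard move from $z$ to $z'$,

$$N_{z'}(Td)\le e^\kappa N_z(d).\tag{12}$$

Applying (12) to soft moves in both directions gives

$$|N_z(d)-N_{z'}(d)|\le C(|a|+|w|)\,|d|.\tag{13}$$

Applying it to hard moves and using (9) gives

$$|a||w|\le C\,a\cdot w.\tag{14}$$

*Step 3. Sobolev regularity.*

Inequality (14) is preserved by mollifying $h$. So the Hessian $Q_*$ of a mollification satisfies $|Q_*e|\le C\,e\cdot Q_*e$ for unit vectors $e$. Take $e$ with component $1/(2C)$ along the top eigenvector. This shows that the larger eigenvalue is at most $4C^2$ times the smaller. Thus the mollified gradients are $4C^2$-quasiregular.

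We use two standard facts [AIM]. A locally uniform limit of $K$-quasiregular planar maps is $K$-quasiregular. A nonconstant quasiregular map lies in $W^{1,q}_{\rm loc}$ for some $q>2$ and has positive Jacobian almost everywhere.

Our $\nabla h$ is nonconstant, since the ray is spanning. Therefore $Q=D^2h\in L^q_{\rm loc}$, and at a.e. point $\nabla h$ is differentiable with $Q>0$.

*Step 4. Lipschitz regularity.*

At such a point $z$, let $z'\to z$ along a line in (12), using hard moves. By (9) and (13), every $\langle\cdot,\cdot\rangle_z$-orthogonal projection onto a line is nonexpanding for $N_z$. Products of these projections, as in Lemma 3, give $N_z(d')\le N_z(d)$ whenever $|d'|_z=|d|_z$. So $N_z$ is a multiple of $|\cdot|_z$.

By continuity, $N_z(d)^2=d\cdot M(z)d$ for every $z$, where $M$ is bounded and uniformly positive definite. Almost everywhere,

$$\operatorname{cof}Q=\lambda M,\qquad\lambda>0,\qquad \lambda\asymp|Q|.$$

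Taking difference quotients in (13) gives $M\in W^{1,q}_{\rm loc}$ and $|\nabla M|\le C(1+\lambda)$.

Test the identity $\operatorname{div}\operatorname{cof}Q=0$ with $M^{-1}\psi$, where $\psi$ is a smooth compactly supported vector field. This gives

$$\Big|\int\lambda\operatorname{div}\psi\Big|\le C\int\lambda(1+\lambda)|\psi|.$$

Hence $\lambda\in W^{1,1}_{\rm loc}$ and $|\nabla\lambda|\le C\lambda(1+\lambda)$. The gradients of $\log(\lambda+\eta)$ are therefore bounded in $L^q_{\rm loc}$, uniformly in $\eta>0$. By Morrey's inequality, $\lambda$ is locally bounded above and away from zero. So $M$ and $\lambda$ are locally Lipschitz, and any smaller disc is a regular chart. ∎

### Proof of the negative statements in Theorems A and B

If the unit sphere contains a segment, a linear function has several gradient rays from $0$. So assume that $F$ is strictly convex and $\dim X\ge3$.

Suppose that $X$ has uniqueness. By Proposition 6, Proposition 4, Lemma 2 and Lemma 5, every three-dimensional subspace is Randers. Then the odd part of $F$ is additive and the even part satisfies the parallelogram law, so $F$ is Randers. If $X$ is a Banach space, it is therefore a Hilbert space.

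If $F$ is a non-Randers Minkowski norm, then some three-dimensional subspace is not Randers, and all its small charts are regular. Lemma 5, Proposition 4 and Lemma 2(c) give a convex $C^1$ function with two gradient curves from one point. This also violates (1).

It remains to disprove (1) for a non-Euclidean Randers norm with $n\ge3$. Choose $Y$ on which $F$ is not symmetric. For a suitable Euclidean structure on $Y$,

$$H(p)=|p|+W\cdot p,\qquad 0<|W|<1,\qquad u(p)=p/|p|+W .$$

The form $|d|_z^2$ on $\ker\xi_z$ is dual to $D^2H(z,1)$. So it is a multiple of the Euclidean form $|\delta|^2$, and the rotations of Lemma 3 preserve $|\delta|$ in the limit $\varepsilon\to0$.

Choose the chart and $\delta=(d,0)\in\ker\xi_0$ so that $u_0\cdot\delta=W\cdot\delta<0$. Let $z=sd$ with $s>0$ small, so that $\xi_z(\delta)>0$. As $r\to0$, the image of $\delta$ under a move from $0$ to $z$ tends to $\delta-\xi_z(\delta)u_z$, which is longer than $\delta$. Fix a standard move that multiplies $|\delta|$ by some $\Gamma>1$.

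Now form a closed standard chain as follows, using Lemma 3 for the projection and the rotations.

1. Project onto $\mathbb Rd$ at $0$.
2. Make the fixed move to $z$.
3. Rotate at $z$ into the direction $z^\perp$.
4. Return to $0$ by a soft move, which fixes this vector of $Y$.
5. Rotate at $0$ into the direction $d$.

As $\varepsilon\to0$, the matrix of this chain tends to $\Gamma$ times a projection. So for small $\varepsilon$ its powers are unbounded. Lemma 2(b),(c), applied to repetitions of the chain, disproves (1). ∎

**Remark 7.** Let $1<q<\infty$ and $q\ne2$. In the open positive octant, the dual sphere of $\ell_q^3$ is smooth, positively curved, and nowhere part of a quadric. By the Maschke–Pick–Berwald theorem, Proposition 4 applies there. So uniqueness fails for a convex $C^1$ function on $\ell_q^3$. Since the chain is bounded, it also fails for a Lipschitz convex function on every $L^q$ space of dimension at least three.

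## 5. The positive statements

The Hilbert case is classical. A gradient curve starting at a minimizer is constant, by the energy identity. So for uniqueness it suffices to treat a short time interval and an initial point $x_0$ that is not a minimizer.

### 5.1. Strictly convex symmetric planes

Let $x,y$ be gradient curves from $x_0$, with covectors $p,\tilde p$. Near $t=0$, the function $s=f(x_0)-f(x(t))$ has derivative $H(p)^2>0$ almost everywhere, so its inverse is absolutely continuous. Use $s$ as the parameter of $x$, and reparametrize $y$ in the same way. Then

$$\dot x=u(p)/H(p),\qquad dt/ds=F(\dot x)^2 .$$

For $\delta=y(s)-x(s)$, convexity gives $p(\delta)\ge0\ge\tilde p(\delta)$.

Consider the antinorm $N(\delta)=\max_{F(v)\le1}\det(v,\delta)$; see [MS]. For $\delta\ne0$ the maximizer $u_*$ is unique, and $dN(\delta)=\det(u_*,\cdot)$.

Write $u(p)=c_1u_*+c_2\delta$. By symmetry of $F$, we have $|c_1|\le1$, and $c_1u_*$ lies in the unit ball. If $c_2<0$, then $p(c_1u_*)\ge p(u(p))$, contradicting the uniqueness of the maximizer $u(p)$. Thus $\det(u_*,u(p))\ge0$. Applying this to $-\tilde p$ gives $\det(u_*,u(\tilde p))\le0$.

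Hence $N(\delta)$ is nonincreasing, so $\delta=0$. The formula for $dt/ds$ shows that the time parameters agree too. This completes the proof of Theorem A. ∎

### 5.2. Smooth convex functions

Let $F$ be a Minkowski norm and let $f$ be smooth and convex. The field $V=D(H^2/2)(-df)$ is locally Lipschitz. Its flow $\Phi_t$ fixes the minimizers and preserves their complement, where it is smooth. Along a nonconstant trajectory put

$$p=-df,\quad\rho=H(p),\quad\xi=p/\rho,\quad u=DH(p),\quad S=\rho D^2H(p),\quad B=D^2f\ge0 .$$

The range of $S$ is $\ker\xi$. From $p'=-\rho Bu$ we obtain

$$\rho'=-\rho B(u,u),\qquad u'=-SBu,\qquad\xi'=-Bu+B(u,u)\xi .$$

In particular the speed $\rho$ is nonincreasing, so $\Phi_t$ exists for all $t\ge0$.

A variation $\delta$ solves $\delta'=-B(u,\delta)u-SB\delta$. Write $\delta=\alpha u+e$, where $\alpha=\xi(\delta)$ and $e\in\ker\xi$. Substitution gives

$$\alpha'=-\alpha B(u,u)-2B(u,e),\qquad e'=B(u,e)u-SBe .$$

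Consequently,

$$\tfrac12(\alpha^2)'=B(e,e)-B(\delta,\delta)\le B(e,e).\tag{15}$$

**Dimension at most two.** If $n=1$, then $e=0$ and $|\alpha|$ is nonincreasing. If $n=2$, let $\tau\in\ker\xi$ satisfy $\det(u,\tau)=1$. Then $S=m\,\tau\otimes\tau$ with $m\ge m_0(F)>0$, and $e=\Delta\tau$ with $\Delta=\det(u,e)$. Since $u'$ is parallel to $e$,

$$\tfrac12(\Delta^2)'=-mB(e,e).$$

By (15), $\alpha^2+\Delta^2/m_0$ is nonincreasing. This quantity is comparable to $|\delta|^2$. So $\Phi_t$ is Lipschitz, with a constant depending only on $F$.

**Randers norms.** Write $H(p)=|p|+W\cdot p$ with $|W|<1$. Put $\nu=p/|p|$ and $\gamma=1+W\cdot\nu$. Then

$$u=\nu+W,\qquad S=\gamma(I-\nu\otimes\nu),\qquad e\perp\nu,$$

and therefore

$$(W\cdot e)^2\le\big(1-(W\cdot\nu)^2\big)|e|^2\le2\gamma|e|^2.$$

Let $E=|e|^2+\frac12(1-|W|)\alpha^2$. By (15) and the Cauchy–Schwarz inequality for $B$,

$$\tfrac12E'\le(W\cdot e)B(u,e)-\tfrac\gamma2B(e,e)\le\frac{(W\cdot e)^2}{2\gamma}B(u,u)\le E\,B(u,u).$$

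Thus $\rho^2E$ is nonincreasing, and

$$\|D\Phi_t(x)\|\le C(F)\,\frac{\rho(x)}{\rho(\Phi_tx)}.\tag{16}$$

### 5.3. General convex functions

The Moreau envelopes

$$g_j(x)=\min_y\Big\{f(y)+\frac j2F(y-x)^2\Big\}$$

are convex and $C^1$, and they increase to $f$. If $y_j$ is the minimizer and $p_j=-dg_j(x)$, then $p_j\in-\partial f(y_j)$ and $j(y_j-x)=D(H^2/2)(p_j)$.

For $p\in-\partial f(x)$, monotonicity gives $(p-p_j)(y_j-x)\ge0$, and so $H(p_j)\le H(p)$. Thus, wherever $\partial f(x)\ne\emptyset$, we have $y_j\to x$, and $p_j$ converges to the unique element of $-\partial f(x)$ of least norm.

Mollify $g_j$ to a smooth convex $f_j$ with $\|f_j-g_j\|_{C^1(B_j(0))}\le1/j$. Denote the associated objects by $V_j,\Phi^j,\rho_j$. For every gradient curve $x$ of $f$ and every $T$, dominated convergence gives

$$V_j(x)\to x'\ \text{ in }L^2(0,T),\qquad\text{with}\quad\rho_j(x)\le C(1+|x'|)\ \text{ for large } j.$$

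Let $L_j(t)$ be the local Lipschitz constant of $\Phi^j_{T-t}$ at $x(t)$. Differentiating $t\mapsto\Phi^j_{T-t}(x(t))$ gives the usual error formula for Lipschitz semigroups (compare [Bs]):

$$|x(T)-\Phi^j_T(x(0))|\le\int_0^TL_j(t)\,|x'-V_j(x)|\,dt.\tag{17}$$

If $n\le2$, then $L_j\le C(F)$. So every gradient curve satisfies $x(T)=\lim_j\Phi^j_T(x(0))$, and (1) follows.

Now let $F$ be Randers, and suppose that $x_0=x(0)$ is not a minimizer. Choose $v$ and $\eta>0$ with $f(v)<f(x_0)-3\eta$. Since $g_j\uparrow f$, there is a ball $\mathcal B$ about $x_0$ on which $f_j>f(x_0)-\eta$ for all large $j$. Comparing with $f_j(v)$ and using convexity, we get $\rho_j\ge c>0$ on $\mathcal B$.

A trajectory of $V_j$ starting at $x(t)$ dissipates at most $2\eta$ while it stays in $\mathcal B$. So it travels at most $C\sqrt{\eta T}$ within $\mathcal B$ in time $T$. For small $T$, all trajectories used in (17) therefore stay in $\mathcal B$.

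Now (16) gives $L_j(t)\le C(1+|x'(t)|)$, and the right side of (17) tends to zero. Hence $x(T)$ is determined by $x_0$. This completes the proof of Theorem B. ∎

## 6. Heat flow

If $F$ is Riemannian, compactness gives a lower bound $K$ for the weighted Ricci curvature, and $P_t$ is $e^{-Kt}$-Lipschitz for $W_2$ [vRS, AGS2]. From now on assume that $F$ is not Riemannian. The conclusion is unchanged if we measure distances with an auxiliary Riemannian metric, so the orientation of the Wasserstein distance does not matter.

Let $\mathcal A(x,p)=\partial_p(H(x,p)^2/2)$. This map is positively homogeneous, uniformly Lipschitz and strongly monotone in $p$. Locally it satisfies $|\mathcal A(x,p)-\mathcal A(\tilde x,p)|\le C|x-\tilde x||p|$. The heat equation

$$\partial_tv=\operatorname{div}_{\mathfrak m}\mathcal A(x,dv)$$

is the $L^2(\mathfrak m)$ gradient flow of $\mathcal E(v)=\frac12\int H(dv)^2\,d\mathfrak m$.

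We use the following standard properties [Br, OS1]. The map $P_t$ is nonexpanding in $L^2$ and preserves mass and order. It satisfies $P_t(c+\lambda v)=c+\lambda P_tv$ for constants $c$ and $\lambda\ge0$. For $0<t\le T$,

$$t\|\partial_tP_tv\|_2+\sqrt t\,\|P_tv\|_{H^1}+\|P_\cdot v\|_{L^2(0,T;H^1)}\le C_T\|v\|_2.$$

**Lemma 8.** *(a) If $v_k\rightharpoonup v$ in $L^2$ and $t_k\to t>0$, then $P_{t_k}v_k\to P_tv$ in $L^2$. (b) If $v\ne0$, then $P_tv\ne0$.*

*Proof.* (a) The orbits are bounded in $L^2(0,T;H^1)\cap H^1(0,T;H^{-1})$, which embeds in $C([0,T];L^2)$. They are precompact in $C_{\rm loc}((0,T];L^2)$. Every limit is continuous in $L^2$, has initial value $v$, and is an orbit of the semigroup for positive times. So it equals $P_\cdot v$.

(b) Put $y=\|P_tv\|_2^2$. Homogeneity gives $y'=-4\mathcal E(P_tv)$, and so $y''=4\|\partial_tP_tv\|_2^2$. By the Cauchy–Schwarz inequality, $(y')^2\le yy''$. Thus $\log y$ is convex as long as it is finite, and it cannot reach $-\infty$ in finite time. ∎

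The key point is that a rapid oscillation leaves a net flux behind as it decays.

**Proposition 9.** *There are a nonzero $g\in L^2(M)$ and smooth, uniformly bounded vector fields $E_k\rightharpoonup0$ in $L^2$ such that, for all $v\in L^2(M)$ and $t>0$,*

$$P_t(v+\operatorname{div}_{\mathfrak m}E_k)\to P_t(v+g)\quad\text{in }L^2.$$

*Proof.* Choose $x_0$ at which $\mathcal A(x_0,\cdot)$ is not linear. Use coordinates near $x_0$ in which $\mathfrak m$ is Lebesgue measure.

*Step 1. A cell problem.* For fixed $x$ and mean-zero $w_0\in L^2(\mathbb T^n)$, solve

$$\partial_sw=\operatorname{div}_y\mathcal A(x,\nabla_yw),\qquad w(0)=w_0.$$

Let $\tilde w$ be the solution with data $(\tilde x,\tilde w_0)$. The energy estimate and the Poincaré inequality give, for some $c>0$,

$$\sup_se^{cs}\|w-\tilde w\|_2^2+\int_0^\infty e^{cs}\|w-\tilde w\|_{H^1}^2\,ds\le C\big(\|w_0-\tilde w_0\|_2^2+|x-\tilde x|^2\|w_0\|_2^2\big).\tag{18}$$

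One first proves this for $\tilde w=0$ and $\tilde x=x$, and then uses that bound for the term coming from $x\ne\tilde x$. It follows that the total flux

$$\Psi_x(w_0)=\int_0^\infty\!\!\int_{\mathbb T^n}\mathcal A(x,\nabla_yw)\,dy\,ds$$

is locally Lipschitz in $(x,w_0)$.

We claim that $\Psi_{x_0}\not\equiv0$. Otherwise, for every $s$,

$$\int_0^s\!\!\int_{\mathbb T^n}\mathcal A(x_0,\nabla w)=\Psi_{x_0}(w_0)-\Psi_{x_0}(w(s))=0.$$

Solutions with $H^1$ data are continuous in $H^1$. Differentiating at $s=0$ therefore gives $\int\mathcal A(x_0,\nabla w_0)\,dy=0$ for all $w_0\in H^1$.

Let $p_0,\dots,p_n$ span $\mathbb R^n$ and have sum zero. For small $\eta>0$, the function $\max\{0,\min_i(\eta+p_i\cdot y)\}$ is supported in a small simplex. Its gradient has integral zero, so it takes the values $p_i$ on sets of equal volume. Subtracting its mean and using it as $w_0$, we get $\sum_i\mathcal A(x_0,p_i)=0$.

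By continuity this holds whenever $\sum_ip_i=0$. Together with positive homogeneity, it makes $\mathcal A(x_0,\cdot)$ linear. This contradiction proves the claim.

Fix a smooth mean-zero $w_0$ with $\Psi_{x_0}(w_0)\ne0$. Write $w_0=\operatorname{div}_yV$, with $V$ smooth and of mean zero. Choose a smooth cutoff $\chi\ge0$ near $x_0$ such that the Lipschitz field $b(x)=\chi(x)\Psi_x(w_0)$ has nonzero integral. A compactly supported divergence-free field has integral zero, so

$$g:=\operatorname{div}b\ne0.$$

*Step 2. An approximate solution.* Let $w(x,s,y)$ solve the cell problem with parameter $x$ and datum $\chi(x)w_0$. Put $\Sigma=\mathcal A(x,\nabla_yw)$. By homogeneity, $\iint\Sigma\,dy\,ds=b(x)$. By (18), the functions $w,\nabla_xw,\nabla_yw,\Sigma,\nabla_x\Sigma$ belong to $L^2(e^{cs}dx\,ds\,dy)$.

For $\ell>0$ and $\vartheta\in\mathbb T^n$, write

$$[G](t,x)=G(x,t/\ell^2,x/\ell+\vartheta).$$

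The average over $\vartheta$ of $\|[G](t)\|_2^2$ equals $\|G(\cdot,t/\ell^2,\cdot)\|_2^2$.

Put $Z=\ell^{-1}[w]$. The substitution is linear in $(t,x,\vartheta)$, so the chain rule holds in distributions for a.e. $\vartheta$. It gives

$$\partial_tZ=\operatorname{div}\big(\mathcal A(x,dZ)+R_1\big)+R_2,$$

where

$$R_1=\ell^{-2}[\Sigma]-\mathcal A(x,dZ),\qquad|R_1|\le C\ell^{-1}|[\nabla_xw]|,\qquad R_2=-\ell^{-2}[\operatorname{div}_x\Sigma].$$

It follows that the average over $\vartheta$ of

$$\|R_1\|_{L^2_tL^2_x}+\|R_2\|_{L^1_tL^2_x}+\|Z(\ell)\|_2\tag{19}$$

is bounded as $\ell\to0$. Moreover,

$$\int_0^\ell\ell^{-2}[\Sigma]\,dt=\int_0^{1/\ell}\Sigma(x,s,x/\ell+\vartheta)\,ds\longrightarrow b\tag{20}$$

in $L^2(d\vartheta;H^{-1})$. To see this, approximate $\int_0^\infty\Sigma\,ds$ in $L^2(dx\,dy)$ by trigonometric polynomials in $y$ with smooth coefficients.

By Chebyshev's inequality we can choose $\vartheta=\vartheta_\ell$ so that (19) stays bounded and (20) holds in $H^{-1}$. Put

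$$E^\ell=\chi(x)V(x/\ell+\vartheta_\ell).$$

These fields are smooth and uniformly bounded, and they converge weakly to zero. Also $\operatorname{div}E^\ell-Z(0)$ is uniformly bounded.

*Step 3. The limit.* Let $v_\ell(t)=P_t(v+\operatorname{div}E^\ell)$. Test the equation for $v_\ell-Z$ with $v_\ell-Z$. Strong monotonicity and (19) give

$$\sup_{t\le1}\|v_\ell-Z\|_2+\|d(v_\ell-Z)\|_{L^2(0,1;L^2)}\le C.$$

In particular, $v_\ell(\ell)$ is bounded in $L^2$. Furthermore,

$$\big|\mathcal A(x,dv_\ell)-\ell^{-2}[\Sigma]\big|\le C|d(v_\ell-Z)|+|R_1|,$$

and the integral of the right side over $0<t<\ell$ is $O(\sqrt\ell)$ in $L^2$. Hence (20) gives

$$v_\ell(\ell)=v+\operatorname{div}E^\ell+\operatorname{div}\int_0^\ell\mathcal A(x,dv_\ell)\,dt\longrightarrow v+g$$

in distributions, and therefore weakly in $L^2$. By Lemma 8(a), $v_\ell(t)=P_{t-\ell}v_\ell(\ell)\to P_t(v+g)$. Take $E_k=E^{1/k}$. ∎

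**Proof of Theorem C.** By homogeneity, Proposition 9 also holds with $E_k/N$ and $g/N$ in place of $E_k$ and $g$. Write $g$ as a sum of $N$ copies of $g/N$. Replace these copies one at a time by $\operatorname{div}E_{k_i}/N$.

At step $i$, choose $k_i$ so large that the image under $P_t$ changes by at most $N^{-2}$ in $L^2$, and that $|\langle E_{k_i},E_{k_j}\rangle_{L^2}|\le1/N$ for all $j<i$. Then $\bar E_N=\frac1N\sum_iE_{k_i}$ satisfies

$$\|\bar E_N\|_\infty\le C,\qquad\|\bar E_N\|_2^2\le C/N,\qquad\|P_t(\operatorname{div}\bar E_N)-P_tg\|_2\le1/N.$$

In particular $\|\bar E_N\|_q\to0$.

Let $\rho_N=1+\varepsilon_N\operatorname{div}\bar E_N$, with $\varepsilon_N>0$ so small that $|\rho_N-1|\le1/(2N)$. The linear interpolation from $1$ to $\rho_N$ solves the continuity equation with a velocity of length at most $2\varepsilon_N|\bar E_N|$. Hence

$$W_q(\rho_N\mathfrak m,\mathfrak m)\le C\varepsilon_N\|\bar E_N\|_q=o(\varepsilon_N).$$

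By Lemma 8(b), there is a smooth $1$-Lipschitz function $\psi$ with $\int\psi\,P_tg\,d\mathfrak m>0$. Therefore, for large $N$,

$$W_1((P_t\rho_N)\mathfrak m,\mathfrak m)\ge\varepsilon_N\int\psi\,P_t(\operatorname{div}\bar E_N)\,d\mathfrak m\ge c\,\varepsilon_N .$$

So the ratio in Theorem C tends to infinity. Since $W_1\le W_2$, the case $q=2$ shows that $P_t$ is not Lipschitz for $W_2$. ∎
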